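\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Assumption}{Assumption}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\Fc{\mathcal F}\def\Gc{\mathcal G}\def\Rc{\mathcal R}\def\Ec{\mathcal E}\def\Zc{\mathcal Z}
\def\RP{\mathrm{RP}^1}\def\eps{\varepsilon}\def\1{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\title{Anderson Localization for Nondeterministic Ergodic Potentials in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
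We study discrete Schr\"odinger operators on the line whose potential is ergodic and nondeterministic in the sense of Kotani, meaning that its future is not a function of its past. We prove that the spectrum is almost surely pure point, with exponentially decaying eigenfunctions, wherever the Lyapunov exponent is positive. Only a logarithmic moment is required, with no mixing and no regularity of the distribution. Anderson localization is therefore equivalent to positivity of the exponent almost everywhere for the density of states. If the values of the potential in some finite window cannot be recovered from the remaining ones, we show that the exponent has finitely many zeros, so that the whole spectrum is localized. We also obtain localization for the whole-line doubling map model, for every non-constant H\"older sampling function and every nonzero coupling.

\vspace{6mm}
\noindent{\bf Key words:} Anderson localization, ergodic Schr\"odinger operator, Kotani theory, Lyapunov exponent, polar set, doubling map.

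\vspace{3mm}
\noindent{\bf AMS 2020 subject classifications:} 47B80, 82B44, 37H15, 60G10
\end{abstract}

\section{Introduction}

The idea that disorder can trap a quantum particle goes back to Anderson \cite{and}. The first proofs, due to Goldsheid, Molchanov and Pastur \cite{gmp} and to Kunz and Souillard \cite{ks}, were one-dimensional. The line has remained the natural place to ask how much randomness the phenomenon needs.

Given a stationary ergodic sequence $(V_n)_{n\in\Z}$ of real random variables, consider on $\ell^2(\Z)$ the operator
\begin{equation}\label{eq.H}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+V_n\psi(n).
\end{equation}
One speaks of Anderson localization when $H$ almost surely has an orthonormal basis of exponentially decaying eigenfunctions. The expected rate of decay at the energy $E$ is the Lyapunov exponent $\gamma(E)$.

Kotani \cite{kot} discovered that a very weak form of randomness already has spectral consequences (see Simon \cite{sim83} for the discrete case). If a bounded potential is nondeterministic, that is if $V_1$ is not a function of $(V_n)_{n\le0}$, then $\gamma>0$ Lebesgue almost everywhere and there is no absolutely continuous spectrum. This leaves room for singular continuous spectrum, which positivity of $\gamma$ does not exclude, as shown by the quasi-periodic examples of Avron and Simon \cite{as}. Those examples are deterministic. The question we settle is whether positivity of $\gamma$ implies localization for every nondeterministic potential.

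The earlier answers known to us require more structure. Spectral averaging, as developed by Kotani \cite{kot86} and by Simon and Wolff \cite{sw}, needs conditional distributions with an absolutely continuous component. Singular distributions were reached by Carmona, Klein and Martinelli \cite{ckm}, for i.i.d.\ potentials with a fractional moment. Shorter proofs for bounded i.i.d.\ potentials, based on large deviations, were given by Bucaj et al.\ \cite{seven} and by Jitomirskaya and Zhu \cite{jz}. Independent words were treated by Damanik, Sims and Stolz \cite{dss}, and independent non-stationary potentials by Gorodetski and Kleptsyn \cite{gk}. For potentials generated by hyperbolic dynamics, Bourgain and Schlag \cite{bs} proved localization at small coupling in most of the spectrum. Avila, Damanik and Zhang \cite{adz1} later showed, for a large class of such systems and at any coupling, that the zeros of $\gamma$ form a discrete set. They obtained localization in \cite{adz2} for sampling functions which are small or locally constant. The survey \cite{dam} gives further background.

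The difficulty for a general process is that the ergodic theorem has no rate, so that summable large deviation bounds are unavailable. Our way around it starts from a control problem. Imagine an opponent who has seen $(V_n)_{n\le0}$ and chooses a unit vector $v$ in order to make the solution with initial condition $v$ grow as slowly as possible. If $M_n(E)$ is the transfer matrix across $[1,n]$, the value of this problem is
\begin{equation}\label{eq.L}
L_n(E):=\inf_v\ \E\big[\log|M_n(E)v|\big].
\end{equation}
When $L_n(E)/n$ comes close to $\gamma(E)$, the logarithmic growth of a solution splits into a martingale part and a predictable part. The first obeys exponential bounds conditionally on the past. The second is bounded below by a Birkhoff sum which is the same for all nearby energies, and for this single sum almost sure convergence is enough.

The paper contains three main steps. First, we prove localization at every energy where $\gamma>0$ and the opponent gains nothing. Here we insert the above decomposition into the elimination of double resonances of \cite{jz}; martingale deviation bounds already appear in \cite{bs}. Second, we show that the other energies with $\gamma>0$ are not charged by the density of states. An argument in the manner of Furstenberg and Kifer \cite{fk} shows that at such an energy the past determines the decaying solution. Comparing two futures with a common past then produces polynomials which are abnormally small at that energy, and this can only happen on a polar set. The potential theory involved was applied to ergodic operators by Craig and Simon \cite{cs} and Simon \cite{sim07}. These two steps give our main result, Theorem \ref{th.main}. Third, we prove that only finitely many energies are exceptional when the potential cannot be interpolated. We do not decide whether the zero set of $\gamma$ can carry spectral mass for some other nondeterministic potential.

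Section \ref{sec.prel} fixes the framework and lists the classical results which we use. The three steps occupy Sections \ref{sec.est}, \ref{sec.exc} and \ref{sec.fin}, and Section \ref{sec.dbl} deals with the doubling map.

\section{Preliminaries}\label{sec.prel}

We work on $\Omega:=\R^\Z$, with coordinates $(V_n)_{n\in\Z}$ and shift $(T\omega)_n:=\omega_{n+1}$. Throughout, $\P$ is a $T$-invariant ergodic probability measure such that
\[
\E\big[\log(1+|V_0|)\big]<+\infty .
\]
We set $\Fc_k:=\sigma(V_n,\ n\le k)$ and $\Gc_k:=\sigma(V_n,\ n>k)$. Measurability with respect to these $\sigma$-fields is understood up to null sets. Birkhoff's theorem, applied to $T$ and $T^{-1}$, gives for every $f\in L^1(\P)$
\begin{equation}\label{eq.birk}
\max_{-5n\le a\le b\le5n}\Big|\sum_{k=a}^b\big(f\circ T^k-\E[f]\big)\Big|=o(n),\quad\P-a.s.
\end{equation}

\subsection{The operator and its transfer matrices}

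The operator \eqref{eq.H} is self-adjoint on $\{\psi\in\ell^2(\Z):V\psi\in\ell^2(\Z)\}$. Its density of states is the probability measure $\nu(B):=\E[\langle\delta_0,\1_B(H)\delta_0\rangle]$. By stationarity, for a Borel set $B\subset\R$,
\begin{equation}\label{eq.dos}
\nu(B)=0\quad\Longleftrightarrow\quad\1_B(H)=0,\ \P-a.s.
\end{equation}
A \emph{solution at energy $E$} is a sequence, not necessarily in $\ell^2$, which satisfies $H\psi=E\psi$ at each site. For $z\in\C$ and an integer interval $I=[a,b]$ with $|I|$ sites, put
\[
A_z(t):=\begin{pmatrix}z-t&-1\\1&0\end{pmatrix},\qquad M_I(z):=A_z(V_b)\cdots A_z(V_a),\qquad D_I(z):=\det(z-H_I),
\]
where $H_I$ is the restriction of $H$ to $I$. We write $M_n:=M_{[1,n]}$, $M_\emptyset:=\mathrm{Id}$ and $D_\emptyset:=1$, and we denote by $(e_1,e_2)$ the canonical basis of $\R^2$. For a solution $\psi$, the matrix $M_I(E)$ sends $(\psi(a),\psi(a-1))$ to $(\psi(b+1),\psi(b))$. For $a<b$ one has
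\begin{equation}\label{eq.entries}
M_{[a,b]}=\begin{pmatrix}D_{[a,b]}&-D_{[a+1,b]}\\ D_{[a,b-1]}&-D_{[a+1,b-1]}\end{pmatrix},
\end{equation}
and Cramer's rule gives, for $x\in[a,b]$,
\begin{equation}\label{eq.cramer}
D_{[a,b]}(E)\psi(x)=D_{[x+1,b]}(E)\psi(a-1)+D_{[a,x-1]}(E)\psi(b+1).
\end{equation}
Note that $\|M_I^{-1}\|=\|M_I\|\ge1$ and $\|A_z(t)\|\le(1+|z|)(1+|t|)$. Hence by \eqref{eq.birk}, almost surely, for every fixed $m$,
\begin{equation}\label{eq.short}
\log\|M_I(z)\|=o(n)\quad\text{uniformly for $I\subset[-5n,5n]$, $|I|\le m$ and bounded $z$.}
\end{equation}

\subsection{The Lyapunov exponent and its main properties}

Let $\gamma(z):=\inf_n\frac1n\E[\log\|M_n(z)\|]\ge0$ and $\Zc:=\{E\in\R:\gamma(E)=0\}$. We identify a point of the projective line $\RP$ with either of its unit vectors. The following four results are classical, see \cite{cl,pf}.

\begin{itemize}
\item \emph{Furstenberg--Kesten.} For each $z\in\C$, $\frac1n\log\|M_n(z)\|\to\gamma(z)$ almost surely.

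\item \emph{Thouless.} One has $\int\log(1+|x|)\nu(dx)<+\infty$ and $\gamma(z)=\int\log|z-x|\,\nu(dx)$ for all $z\in\C$. In particular $\gamma$ is subharmonic, hence upper semicontinuous.

\item \emph{Oseledets.} Let $E\in\R\setminus\Zc$. There are random directions $s_E\ne u_E$, respectively $\Gc_0$- and $\Fc_0$-measurable, with $s_E\circ T=A_E(V_1)s_E$ and $u_E\circ T=A_E(V_1)u_E$. Almost surely, $\frac1n\log|M_n(E)v|$ tends to $-\gamma(E)$ for $v=s_E$ and to $\gamma(E)$ for every other direction $v$.

\item \emph{Schnol--Berezanskii.} For each $\omega$, the spectral measure of $H$ is carried by the energies admitting a nonzero solution with $|\psi(x)|\le C(1+|x|)$.
\end{itemize}

We also need two facts from potential theory in the plane.

\begin{Lemma}\label{lem.polar}
{\rm(i)} The measure $\nu$ vanishes on Borel polar sets, and in particular on countable sets.

{\rm(ii)} Let $w_n$ be subharmonic functions on $\C$, locally uniformly bounded above, which converge Lebesgue almost everywhere to a subharmonic function $w$. Then $\limsup_nw_n=w$ outside a Borel polar set.
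\end{Lemma}

\begin{proof}
(i) Since $\gamma\ge0$, the Thouless formula gives $\int\log^-|E-x|\,\nu(dx)\le\int\log^+|E-x|\,\nu(dx)$, which is locally bounded in $E$. The restriction of $\nu$ to a compact set therefore has finite logarithmic energy. Such a measure does not charge Borel polar sets \cite[Section 3.2]{ran}.

(ii) By the Brelot--Cartan theorem \cite[Section 3.4]{ran}, the upper semicontinuous regularization of $\limsup_nw_n$ is subharmonic and agrees with $\limsup_nw_n$ outside a Borel polar set. Polar sets have zero area, so this regularization equals $w$ almost everywhere. Two subharmonic functions which agree almost everywhere are equal.
\end{proof}

\subsection{The definition of regular energies}

We define $L_n(E)$ by \eqref{eq.L}, the infimum being over all $\Fc_0$-measurable unit vectors $v$ in $\R^2$.

\begin{Definition}
A real energy $E$ is \emph{regular} if $\gamma(E)>0$ and $\sup_{n\ge1}L_n(E)/n\ge\gamma(E)$. We denote by $\Rc$ the set of regular energies, and by $\Ec:=\R\setminus\Rc\supset\Zc$ the set of \emph{exceptional} ones.
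\end{Definition}

\begin{Remark}
These sets are not random. They are Borel, because $\gamma$ is upper semicontinuous and each $L_n$ is continuous. Indeed, $|L_n(E)-L_n(E')|$ is at most $\E[\sup_{|v|=1}|\log|M_n(E)v|-\log|M_n(E')v||]$, to which dominated convergence applies.
\end{Remark}

\subsection{Assumptions}

Our main hypothesis is Kotani's.

\begin{Assumption}\label{ass.nd}
The potential is nondeterministic, that is $V_1$ is not $\Fc_0$-measurable.
\end{Assumption}

In Section \ref{sec.fin} we use a two-sided version.

\begin{Assumption}\label{ass.bi}
For some $\ell\ge1$, the vector $(V_1,\dots,V_\ell)$ is not $\Fc_0\vee\Gc_\ell$-measurable.
\end{Assumption}

\begin{Remark}\label{rem.ass}
For a potential with finitely many values, Assumption \ref{ass.nd} means that the entropy is positive. The reflection $n\mapsto-n$ preserves the spectral type, $\nu$ and $\gamma$, so Theorem \ref{th.main} below also holds if one assumes instead that $V_0$ is not $\Gc_0$-measurable. Assumption \ref{ass.bi} says that the process is not bilaterally deterministic in the sense of Ornstein and Weiss \cite{ow}. It implies Assumption \ref{ass.nd}: if $V_1$ is $\Fc_0$-measurable, then by induction so is every $V_n$.
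\end{Remark}

\section{A priori estimates and localization at regular energies}\label{sec.est}

This section uses neither of the two assumptions. Its goal is the following result.

\begin{Theorem}\label{th.reg}
{\rm(i)} Almost surely, for every $E\in\Rc$, every nonzero solution at energy $E$ with $|\psi(x)|\le C(1+|x|)$ satisfies
\begin{equation}\label{eq.rate}
\lim_{|x|\to\infty}\frac1{|x|}\log\big(|\psi(x)|+|\psi(x+1)|\big)=-\gamma(E).
\end{equation}
In particular the spectrum of $H$ in $\Rc$ is almost surely pure point.

{\rm(ii)} For every compact set $K\subset\Rc$ there are $c>0$ and an almost surely finite random variable $C$ such that
\[
\sup_{t\in\R}\big|\langle\delta_x,e^{-itH}\1_K(H)\delta_0\rangle\big|\le Ce^{-c|x|},\quad x\in\Z.
\]
\end{Theorem}

The proof rests on an upper and a lower estimate for transfer matrices. The upper one is a local form of a theorem of Craig and Simon \cite{cs}.

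\begin{Lemma}\label{lem.up}
For every $E_0\in\R$ and $\eta>0$ there is a bounded open interval $J\ni E_0$ such that, outside a null set independent of $(E_0,\eta)$, we have for all large $n$
\[
\log\|M_I(E)\|\le\gamma(E_0)|I|+\eta n\quad\text{for all $E\in J$ and all intervals }I\subset[-4n,4n].
\]
\end{Lemma}

\begin{proof}
Choose $m$ with $\E[\log\|M_m(E_0)\|]<m(\gamma(E_0)+\eta/10)$. By dominated convergence, the same inequality holds for $\E[U]$, where $U:=\sup_{E\in J}\log\|M_m(E)\|\ge0$ and $J\ni E_0$ is a small interval with rational endpoints. For each residue class modulo $m$, split $I$ into intervals $[k+1,k+m]$ with $k$ in that class, and at most two shorter ones. Averaging over the classes and using \eqref{eq.short} and \eqref{eq.birk}, we get
\[
\log\|M_I(E)\|\le\frac1m\sum_{k+1\in I}U\circ T^k+o(n)\le\Big(\gamma(E_0)+\frac\eta{10}\Big)|I|+o(n).
\]
This suffices, as $|I|\le8n+1$. There are only countably many pairs $(m,J)$, so one null set serves for all of them.
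\end{proof}

Since $\|M_I^{-1}\|=\|M_I\|$, it follows that almost surely, for every real $E$ and every nonzero solution at energy $E$,
\begin{equation}\label{eq.slow}
\liminf_{|x|\to\infty}\frac1{|x|}\log\big(|\psi(x)|+|\psi(x+1)|\big)\ge-\gamma(E).
\end{equation}

We call \emph{$n$-box} an interval $[x-n,x+n]$ contained in $[-4n,4n]$. There are $6n+1$ of them. The next lemma is our substitute for a large deviation theorem.

\begin{Lemma}\label{lem.low}
Let $E_0\in\Rc$, $\gamma_0:=\gamma(E_0)$ and $\eta>0$. There are a bounded open interval $J\ni E_0$, constants $c,C>0$, and events $B_\Lambda(E)$, jointly measurable in $(\omega,E)$, with the following properties.

{\rm(i)} For every $n$-box $\Lambda=[a,b]$ and every $E\in J$, we have $\P\big(B_\Lambda(E)\,\big|\,\Fc_{a-1}\big)\le Ce^{-cn}$.

{\rm(ii)} Almost surely, for all large $n$, for every $n$-box $\Lambda$ and every $E\in J$ such that $B_\Lambda(E)$ does not occur,
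\[
\log|M_\Lambda(E)e_1|\ge(2\gamma_0-\eta)n .
\]
\end{Lemma}

\begin{proof}
{\bf Step 1}: Let $\delta:=\eta/10$ and choose $m$ with $L_m(E_0)\ge m(\gamma_0-\delta)$. For a unit vector $v$, let $\xi(v,\omega)$ be the truncation of $\log|M_m(E_0)v|$ to $[-R,R]$, and put
\[
\theta:=\sup_{E\in J}\ \sup_{|v|=1}\big|\log|M_m(E)v|-\xi(v,\cdot)\big|.
\]
By dominated convergence we may fix $R$ large and $J\ni E_0$ small so that $\E[\theta]\le m\delta$.

Let $\Pi(\omega,d\omega')$ be a regular conditional distribution of $\P$ given $\Fc_0$, and set
\[
\lambda(\omega):=\min_{|v|=1}\int\xi(v,\omega')\,\Pi(\omega,d\omega').
\]
The integral is continuous in $v$. Hence near-minimizers can be selected $\Fc_0$-measurably from a countable dense set, and $\E[\lambda]$ is the infimum of $\E[\xi(v,\cdot)]$ over $\Fc_0$-measurable $v$. Therefore $\E[\lambda]\ge L_m(E_0)-\E[\theta]$, and
\begin{equation}\label{eq.mean}
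\E[\lambda-\theta]\ge m(\gamma_0-3\delta).
\end{equation}

{\bf Step 2}: Fix $\Lambda=[a,b]$ and $E\in J$. For $k\ge a-1$ let $p_k:=M_{[a,k]}(E)e_1$, which is $\Fc_k$-measurable, and $Y_k:=\xi(p_k/|p_k|,T^k\omega)$. Then $Y_k$ is $\Fc_{k+m}$-measurable and $|Y_k|\le R$. By stationarity, a version of $\E[Y_k|\Fc_k]$ is
\[
\overline Y_k:=\int\xi(p_k/|p_k|,\omega')\,\Pi(T^k\omega,d\omega'),
\]
and this version satisfies $\overline Y_k\ge\lambda\circ T^k$ for all $(\omega,E)$. Define
\[
B_\Lambda(E):=\Big\{\sum_{k=a-1}^{b-1}(Y_k-\overline Y_k)<-m\delta|\Lambda|\Big\}.
\]
On this event, the sum over some residue class of $k$ modulo $m$ is below $-\delta|\Lambda|$. Along each class, the summands are martingale differences bounded by $2R$. Azuma's inequality, applied conditionally on $\Fc_{a-1}$, bounds the probability in (i) by $m\exp(-\delta^2|\Lambda|/(8R^2))$.

{\bf Step 3}: By telescoping and \eqref{eq.short}, uniformly in $E\in J$ and in the $n$-box,
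\[
\sum_{k=a-1}^{b-1}\log\frac{|p_{k+m}|}{|p_k|}=\sum_{j=0}^{m-1}\big(\log|p_{b+j}|-\log|p_{a-1+j}|\big)=m\log|p_b|+o(n).
\]
The $k$-th term on the left is at least $Y_k-\theta\circ T^k$. Outside $B_\Lambda(E)$ we thus have
\[
m\log|p_b|\ge\sum_{k=a-1}^{b-1}(\lambda-\theta)\circ T^k-m\delta|\Lambda|-o(n).
\]
The function $\lambda-\theta$ does not depend on $E$. By \eqref{eq.birk} and \eqref{eq.mean}, the right-hand side is at least $m(\gamma_0-4\delta)(2n+1)-o(n)$, which gives (ii).
\end{proof}

We can now rule out double resonances.

\begin{Proposition}\label{prop.res}
Let $E_0\in\Rc$, $\gamma_0:=\gamma(E_0)$ and $\eps>0$. Say that an $n$-box $\Lambda$ is \emph{resonant at $E$} if $|M_\Lambda(E)e_1|\le e^{(2\gamma_0-\eps)n}$. There is an open interval $J\ni E_0$ such that almost surely, for all large $n$, no two disjoint $n$-boxes are resonant at the same $E\in J$.
\end{Proposition}

\begin{proof}
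{\bf Step 1}: Apply Lemma \ref{lem.low} with $\eta=\eps/2$, obtaining $J_1$, $c_1$ and events $B^1_\Lambda(E)$. Let $\kappa:=\min(c_1/2,\eps)$, and let $S_\Lambda$ be the set of $E\in J_1$ at which $\Lambda$ is resonant. By Fubini's theorem and Markov's inequality,
\[
\P\Big(\Leb\{E\in J_1:\ B^1_\Lambda(E)\text{ occurs}\}>e^{-\kappa n}\Big)\le Ce^{-c_1n/2}.
\]
The Borel--Cantelli lemma and Lemma \ref{lem.low}(ii) show that almost surely, for large $n$, the event $G_\Lambda:=\{\Leb(S_\Lambda)\le e^{-\kappa n}\}$ occurs for all $n$-boxes.

Since $|M_\Lambda(E)e_1|^2$ is a monic polynomial in $E$ of degree $4n+2$, the set $S_\Lambda$ has at most $2n+1$ connected components. Its $e^{-\kappa n}$-neighbourhood $N_\Lambda$ therefore satisfies
\begin{equation}\label{eq.nbhd}
\Leb(N_\Lambda)\le(4n+3)e^{-\kappa n}\quad\text{on }G_\Lambda.
\end{equation}
Both $G_\Lambda$ and $N_\Lambda$ depend only on the potential in $\Lambda$.

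{\bf Step 2}: Apply Lemmas \ref{lem.up} and \ref{lem.low} with $\eta=\kappa/4$. We obtain an interval $J_2\subset J_1$ around $E_0$ on which both hold, a constant $c_2$, and events $B^2_\Lambda(E)$. For two disjoint $n$-boxes, with $\Lambda$ to the left of $\Lambda'$, set
\[
X_{\Lambda,\Lambda'}:=\1_{G_\Lambda}\int_{N_\Lambda\cap J_2}\1_{B^2_{\Lambda'}(E')}\,dE'.
\]
Conditioning on the potential to the left of $\Lambda'$ and using \eqref{eq.nbhd}, we find
\[
\E[X_{\Lambda,\Lambda'}]\le C(4n+3)e^{-\kappa n}e^{-c_2n}.
\]
There are $O(n^2)$ pairs of boxes. By Markov's inequality and the Borel--Cantelli lemma, almost surely, for large $n$,
\begin{equation}\label{eq.X}
X_{\Lambda,\Lambda'}<e^{-\kappa n}\quad\text{for all such pairs.}
\end{equation}

{\bf Step 3}: Let $J\ni E_0$ be an open interval whose closure lies in $J_2$. For $\Lambda'=[a,b]$ we have $\partial_EM_{\Lambda'}=\sum_{k=a}^bM_{[k+1,b]}\,e_1e_1^\top M_{[a,k-1]}$. So for large $n$, Lemma \ref{lem.up} gives
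\[
\|\partial_EM_{\Lambda'}\|\le(2n+1)e^{(2\gamma_0+\kappa/2)n}\quad\text{on }J_2.
\]
Suppose that $n$ is large and that $\Lambda$ and $\Lambda'$ are both resonant at some $E\in J$. Every $E'$ with $|E'-E|<e^{-\kappa n}$ belongs to $N_\Lambda\cap J_2$ and satisfies
\[
|M_{\Lambda'}(E')e_1|\le e^{(2\gamma_0-\eps)n}+(2n+1)e^{(2\gamma_0-\kappa/2)n}<e^{(2\gamma_0-\kappa/4)n}.
\]
By Lemma \ref{lem.low}(ii), $B^2_{\Lambda'}(E')$ occurs for all these $E'$. Since $G_\Lambda$ occurs too, $X_{\Lambda,\Lambda'}\ge2e^{-\kappa n}$, contradicting \eqref{eq.X}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.reg}]
Fix an integer $q\ge1$. For $E_0\in\Rc$, put $\gamma_0:=\gamma(E_0)$ and $\eps:=\min(1/q,\gamma_0/4)$. Choose an open interval $J\ni E_0$ on which Proposition \ref{prop.res} holds, Lemma \ref{lem.up} holds with $\eta=\eps/2$, and $\gamma\le\gamma_0+\eps$. Countably many such intervals cover $\Rc$. We discard the corresponding null sets for all $q$.

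Let $n$ be large, let $\psi$ be a solution at an energy $E\in J$, and suppose that the $n$-box $[a,b]$ centred at $y$ is not resonant at $E$. By \eqref{eq.entries}, one of $|D_{[a,b]}(E)|$ and $|D_{[a,b-1]}(E)|$ is at least $\frac12e^{(2\gamma_0-\eps)n}$. Apply \eqref{eq.cramer} at $y$ on the corresponding interval. The two determinants on its right-hand side involve at most $n$ sites, so they are bounded by $e^{(\gamma_0+\eps/2)n}$. Hence
\begin{equation}\label{eq.step}
|\psi(y)|\le e^{-(\gamma_0-2\eps)n}\max_{|y'-y|\le n+1}|\psi(y')|.
\end{equation}
If $x_0\in\{0,1\}$ and $|x|\in\{2n+2,2n+3\}$, the $n$-boxes centred at $x_0$ and $x$ are disjoint. Thus for all $n$ beyond a random threshold, which does not depend on $E\in J$ or on $\psi$, inequality \eqref{eq.step} holds for $y=x_0$ or for $y=x$.

(i) Let $\psi\neq0$ grow at most linearly, and choose $x_0\in\{0,1\}$ with $\psi(x_0)\ne0$. For large $n$, \eqref{eq.step} fails at $x_0$, so it holds at $x$. Let
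\[
r:=\liminf_{|x|\to\infty}\frac{-\log|\psi(x)|}{|x|},
\]
which lies in $[0,\gamma(E)]$ by \eqref{eq.slow}. For $y=x$, the sites in \eqref{eq.step} satisfy $n\le|y'|\le4n$, so the maximum is at most $e^{-rn+o(n)}$. It follows that $2r\ge\gamma_0-2\eps+r$, whence $r\ge\gamma(E)-3/q$. If $E\in\Rc$, this holds for every $q$. Together with \eqref{eq.slow} it proves \eqref{eq.rate}. By the Schnol--Berezanskii theorem, the spectral measure in $\Rc$ is then carried by eigenvalues.

(ii) By compactness we may assume that $K$ is a Borel subset of $\Rc$ contained in one of the intervals $J$. By (i), the range of $\1_K(H)$ has an orthonormal basis $(\psi_j)$ of eigenfunctions. For large $n$ and $|x|\in\{2n+2,2n+3\}$, each $\psi_j$ satisfies \eqref{eq.step} at $0$ or at $x$. By Bessel's inequality,
\[
\sum_j|\psi_j(0)\psi_j(x)|\le e^{-\gamma_0n/2}\sum_{|y|\le4n}\sum_j|\psi_j(y)|^2\le(8n+1)e^{-\gamma_0n/2}.
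\]
The left-hand side dominates $|\langle\delta_x,e^{-itH}\1_K(H)\delta_0\rangle|$ for all $t$.
\end{proof}

\section{Exceptional energies and potential theory}\label{sec.exc}

It remains to understand the set $\Ec$. We first explain what the opponent's success means, and then show that it is rare.

\subsection{When the past determines the decaying solution}

A random probability measure $\mu_\omega$ on $\RP$ is called \emph{equivariant at $E$} if $\mu_{T\omega}$ is almost surely the image of $\mu_\omega$ under $A_E(V_1)$.

\begin{Lemma}\label{lem.pred}
{\rm(i)} For every real $E$ there is an $\Fc_0$-measurable random probability measure which is equivariant at $E$.

{\rm(ii)} If $E\in\Ec\setminus\Zc$, then $s_E$ is $\Fc_0$-measurable.
\end{Lemma}

\begin{proof}
We omit $E$ from the notation.

(i) Let $S(\omega,v):=(T\omega,A(V_1)v)$ on $\Omega\times\RP$. Choose $\Fc_0$-measurable unit vectors $v_n$ with $\E[\log|M_nv_n|]\le L_n+1$. Let $\mu^n_\omega$ be the empirical measure of the $n$ directions
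\[
M_{[1-k,0]}\,v_n(T^{-k}\omega),\qquad0\le k<n.
\]
It is $\Fc_0$-measurable. By stationarity, for $\varphi\in L^1(\P;C(\RP))$,
\begin{equation}\label{eq.ces}
\E\Big[\int\varphi(\omega,v)\,\mu^n_\omega(dv)\Big]=\frac1n\sum_{k=0}^{n-1}\E\big[\varphi\circ S^k(\omega,v_n(\omega))\big].
\end{equation}
The $\Fc_0$-measurable random probability measures form a weak-$*$ compact subset of the dual of the separable space $L^1(\Fc_0;C(\RP))$. Let $\mu$ be the limit of a subsequence of $(\mu^n)$. By conditioning $\varphi$ on $\Fc_0$, the convergence extends to every $\varphi\in L^1(\P;C(\RP))$. For bounded $\varphi$, replacing $\varphi$ by $\varphi\circ S$ changes \eqref{eq.ces} by $O(1/n)$. So $\mathbf m:=\P(d\omega)\mu_\omega(dv)$ is $S$-invariant. As $T$ is invertible, $\mu$ is equivariant.

(ii) Taking $\varphi=\log|A(V_1)v|$ in \eqref{eq.ces} and using invariance, we get for every $k\ge1$
\[
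\int\frac1k\log|M_kv|\,d\mathbf m=\int\log|A(V_1)v|\,d\mathbf m\le\sup_n\frac{L_n}n<\gamma .
\]
The integrands on the left are dominated by Birkhoff averages of $\log\|A(V_1)\|$, so they are uniformly integrable. They tend to $\gamma$ on $\{v\ne s\}$. Hence $\mathbf m(v=s)>0$. The function $\mu_\omega(\{s(\omega)\})$ is $T$-invariant, so it is almost surely a constant $\alpha>0$.

Next, let $f(\omega,v):=\1_{\{v\ne s(\omega)\}}|\sin\angle(v,u(\omega))|$. Since $\det M_k=1$,
\[
f\circ S^k=\frac{f}{|M_kv|\,|M_ku|}\longrightarrow0,\quad\mathbf m-a.e.
\]
By invariance and dominated convergence, $f=0$ $\mathbf m$-almost everywhere. Thus $\mu=\alpha\delta_s+(1-\alpha)\delta_u$. Both $\mu$ and $u$ are $\Fc_0$-measurable, and therefore so is $s$.
\end{proof}

\subsection{Two futures with a common past}

\begin{Proposition}\label{prop.null}
Under Assumption \ref{ass.nd}, we have $\nu(\Ec\setminus\Zc)=0$.
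\end{Proposition}

\begin{proof}
Let $\omega$ and $\omega'$ have law $\P$, share their coordinates $n\le0$, and be conditionally independent given those coordinates. Primes will denote objects built from $\omega'$. By Assumption \ref{ass.nd}, the event $\{V_1\ne V_1'\}$ has positive probability. For $n\ge2$, let $W_n(z)$ be the determinant of the matrix whose rows are the first row of $M_n(z)$ and the first row of $M_n'(z)$. This is a polynomial in $z$, so
\[
w_n:=\frac1n\log|W_n|
\]
is subharmonic. By Birkhoff's theorem, the $w_n$ are almost surely locally uniformly bounded above.

{\bf Step 1}: Fix $E\in\Ec\setminus\Zc$. By Lemma \ref{lem.pred}(ii), $s_E=s_E'$ almost surely. Computing the determinant in an orthonormal basis containing this common direction, we obtain
\[
|W_n(E)|\le|M_n(E)s_E|\,\|M_n'(E)\|+\|M_n(E)\|\,|M_n'(E)s_E'|=e^{o(n)}.
\]
By Fubini's theorem, almost surely,
\begin{equation}\label{eq.small}
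\limsup_nw_n(E)\le0<2\gamma(E)\quad\text{for $\nu$-almost every }E\in\Ec\setminus\Zc.
\end{equation}

{\bf Step 2}: Let $z\in\C\setminus\R$. The ratios $D_{[a+1,b]}/D_{[a,b]}$ and $D_{[a,b-1]}/D_{[a,b]}$ are entries of $(z-H_{[a,b]})^{-1}$, so they are bounded by $1/|\mathrm{Im}\,z|$. By \eqref{eq.entries}, $|D_{[1,n]}(z)|$ is comparable to $\|M_n(z)\|$, with constants depending only on $z$. The Furstenberg--Kesten and Fubini theorems then show that almost surely, for Lebesgue almost every $z\in\C$,
\[
\lim_n\frac1n\log|D_{[1,n]}(z)|=\lim_n\frac1n\log|D'_{[1,n]}(z)|=\gamma(z).
\]
Again by \eqref{eq.entries},
\[
W_n=D_{[1,n]}D'_{[1,n]}\,(g_n-g_n'),\qquad g_n(z):=\frac{D_{[2,n]}(z)}{D_{[1,n]}(z)}=\langle\delta_1,(z-H_{[1,n]})^{-1}\delta_1\rangle .
\]
Finitely supported sequences form a core for the half-line operator $H_{[1,\infty)}$. By strong resolvent convergence, $g_n(z)\to g(z):=\langle\delta_1,(z-H_{[1,\infty)})^{-1}\delta_1\rangle$. Expanding $D_{[1,n]}$ along its first row and letting $n\to\infty$ gives
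\[
|g(z)^{-1}-(z-V_1)|\le1/|\mathrm{Im}\,z| .
\]
On $\{V_1\ne V_1'\}$, the analytic function $g-g'$ is therefore nonzero for large $|\mathrm{Im}\,z|$, and has only isolated zeros in $\C\setminus\R$. Consequently, almost surely on this event, $w_n\to2\gamma$ Lebesgue almost everywhere in $\C$.

{\bf Step 3}: Fix one pair $(\omega,\omega')$ with $V_1\ne V_1'$ for which all the almost sure statements above hold. By Lemma \ref{lem.polar}, $\limsup_nw_n=2\gamma$ outside a polar set, hence $\nu$-almost everywhere. Comparing with \eqref{eq.small}, we conclude that $\nu(\Ec\setminus\Zc)=0$.
\end{proof}

\subsection{Main result}

\begin{Theorem}\label{th.main}
Let $(V_n)_{n\in\Z}$ be stationary, ergodic and nondeterministic, with $\E[\log(1+|V_0|)]<+\infty$.

{\rm(i)} Almost surely, the spectrum of $H$ in $\{E:\gamma(E)>0\}$ is pure point, and every eigenfunction with eigenvalue $E$ in this set decays at the exact rate $\gamma(E)$, in the sense of \eqref{eq.rate}.

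{\rm(ii)} Anderson localization holds if and only if $\gamma>0$ almost everywhere with respect to the density of states.
\end{Theorem}

\begin{proof}
(i) By Proposition \ref{prop.null} and \eqref{eq.dos}, $\1_{\Ec\setminus\Zc}(H)=0$ almost surely. In particular $H$ has no eigenvalue in $\Ec\setminus\Zc$. The rest of $\{\gamma>0\}$ is $\Rc$, where Theorem \ref{th.reg} applies.

(ii) If $\nu(\Zc)=0$, then $\1_\Zc(H)=0$ almost surely and (i) gives localization. If $\nu(\Zc)>0$, then $\1_\Zc(H)\ne0$ with positive probability. Localization would then provide an exponentially decaying eigenfunction with eigenvalue in $\Zc$, which \eqref{eq.slow} forbids.
\end{proof}

\begin{Remark}
Nondeterminism cannot be dropped, by \cite{as}. For bounded nondeterministic potentials, Kotani's theorem gives $\Leb(\Zc)=0$. For these, absolute continuity of the density of states is thus enough for localization.
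\end{Remark}

\section{Potentials which cannot be interpolated}\label{sec.fin}

Under the two-sided assumption, the condition on the Lyapunov exponent is automatic.

\begin{Theorem}\label{th.bi}
Under Assumption \ref{ass.bi}, the set $\Ec$ is finite. In particular $\gamma$ has finitely many real zeros and Anderson localization holds. Moreover, the dynamical bound of Theorem \ref{th.reg}(ii) holds on every compact set which avoids these finitely many exceptional energies.
\end{Theorem}

We will show that exceptional energies are roots of a polynomial. Related uses of analyticity in the energy are found in \cite{dss,adz1}. We rely on the invariance principle of Ledrappier \cite{led} (see also \cite{av}). For the generating $\sigma$-field $\Gc_0$, with respect to which $T$ and $A_E(V_1)$ are measurable, it reads as follows.
\begin{quote}
\emph{If $\gamma(E)=0$, then every random probability measure which is equivariant at $E$ is $\Gc_0$-measurable.}
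\end{quote}
We also need an algebraic lemma. Given $\omega,\omega',\omega''\in\Omega$ and $N\ge1$, set
\begin{equation}\label{eq.gh}
F:=M_N(E)^{-1}M_N'(E),\qquad G:=M_N(E)^{-1}M_N''(E),\qquad\Phi(E):=\det(F^2G^2-G^2F^2).
\end{equation}
Then $\Phi$ is a polynomial of degree at most $16N$.

\begin{Lemma}\label{lem.alg}
Suppose that the first and last sites where $\omega'$ differs from $\omega$ are $i$ and $j$, and that the first and last sites where $\omega''$ differs from $\omega$ are $k$ and $l$. If $1\le i$, $i+2\le j<k$ and $k+2\le l\le N$, then $\Phi\not\equiv0$.
\end{Lemma}

\begin{proof}
{\bf Step 1}: We show that $\tr F\ne0$ and $\tr G\ne0$ for large real $E$. Let $I:=[i+1,j-1]$, which is not empty. Cancelling common factors, we have $\tr F=\tr(M_I^{-1}PM_I'P')$, where
\[
P:=A_E(V_j)^{-1}A_E(V_j')=\begin{pmatrix}1&0\\V_j'-V_j&1\end{pmatrix},\qquad P':=A_E(V_i')A_E(V_i)^{-1}=\begin{pmatrix}1&V_i-V_i'\\0&1\end{pmatrix}.
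\]
As $E\to+\infty$, $E^{-|I|}M_I'\to e_1e_1^\top$ and $E^{-|I|}M_I^{-1}\to e_2e_2^\top$. Hence
\[
E^{-2|I|}\tr F\longrightarrow(V_j'-V_j)(V_i-V_i')\ne0.
\]
The same argument applies to $G$.

{\bf Step 2}: Suppose that $\Phi(E)=0$ for a large real $E$. Two $2\times2$ matrices $X,Y$ with singular commutator have a common eigenvector in $\C^2$. This is clear if they commute. Otherwise their commutator is nilpotent, so it equals $e_1e_2^\top$ in a suitable basis, and the identities $\tr(X[X,Y])=\tr(Y[X,Y])=0$ say that both matrices are upper triangular in that basis.

Thus $F^2$ and $G^2$ have a common eigenvector $v$. Since $F^2=(\tr F)F-\mathrm{Id}$, and likewise for $G$, Step 1 shows that $v$ is an eigenvector of $F$ and of $G$. Let $\psi$ and $\psi'$ be the complex solutions for $\omega$ and $\omega'$ with initial data $(\psi(1),\psi(0))=(\psi'(1),\psi'(0))=v$. Then $\psi'=\psi$ on $(-\infty,i]$, and $\psi'$ is a nonzero multiple of $\psi$ on $[j,\infty)$.

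{\bf Step 3}: Let $K$ bound the three potentials on $[1,N]$, and assume that $\beta:=E-K-1>1$. For $x\in[1,N]$, the equation at $x$ gives, with either choice of sign,
\begin{equation}\label{eq.cone}
|\psi(x\pm1)|\le|\psi(x)|\quad\Longrightarrow\quad|\psi(x\mp1)|\ge\beta|\psi(x)|,
\end{equation}
and the same holds for $\psi'$. We claim that $|\psi(j+1)|>|\psi(j)|$. Otherwise we can iterate \eqref{eq.cone} to the left from $j$, for both $\psi$ and $\psi'$. This gives $\psi(i)=\psi'(i)\neq0$ and
\[
\max\big(|\psi(i+1)|,|\psi'(i+1)|\big)\le|\psi(i)|/\beta.
\]
Subtracting the two equations at the site $i$ yields $|V_i-V_i'|\le2/\beta$, which is false for large $E$. The claim follows.

The mirror image of this argument, applied to $\omega''$, gives $|\psi(k-1)|>|\psi(k)|$. But the claim and \eqref{eq.cone} imply that $|\psi|$ is increasing on $[j,N+1]$, and $k-1\ge j$. This contradiction shows that $\Phi(E)\ne0$ for all large $E$.
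\end{proof}

\begin{proof}[Proof of Theorem \ref{th.bi}]
{\bf Step 1}: We construct a random triple $(\omega,\omega',\omega'')$ whose law does not involve the energy. Let $Q_0$ be the Markov kernel on $\Omega$ which keeps the coordinates outside $[1,\ell]$ and redraws the others from their conditional law. Let $Q_a$ be its translate, which acts on $[a+1,a+\ell]$. The measure $\P$ is reversible for each $Q_a$. If $p(\omega)$ is the probability that $Q_0$ changes $\omega$, then $\E[p]>0$ by Assumption \ref{ass.bi}. By Poincar\'e recurrence, $\E[p\cdot p\circ T^a]>0$ for some $a>\ell$.

Draw $\omega$ from $\P$ and obtain $\omega'$ by applying $Q_0$ and then $Q_a$. Conditioning on the intermediate configuration and using reversibility, we see that both moves change the configuration with probability $\E[p\cdot p\circ T^a]>0$. Let $\pi(\omega)$ be the conditional probability of this event given $\omega$. By recurrence again, $\E[\pi\cdot\pi\circ T^b]>0$ for some $b\ge a+\ell$. Obtain $\omega''$ from $\omega$ by applying $Q_b$ and then $Q_{a+b}$, independently of $\omega'$ given $\omega$. Set $N:=a+b+\ell$.

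The three configurations have law $\P$ and agree outside $[1,N]$. With positive probability, all four moves change the configuration. The hypotheses of Lemma \ref{lem.alg} then hold, so $\Phi\not\equiv0$ with positive probability.

{\bf Step 2}: Fix $E\in\Ec$. There is a random probability measure $\mu$, equivariant at $E$, which is both $\Fc_0$- and $\Gc_0$-measurable. If $\gamma(E)>0$, take $\mu=\delta_{s_E}$ and use Lemma \ref{lem.pred}(ii). If $\gamma(E)=0$, combine Lemma \ref{lem.pred}(i) with Ledrappier's theorem.

Almost surely, $M_N(E)$ maps $\mu_\omega$ to $\mu_{T^N\omega}$. The first measure is a function of $(V_n)_{n\le0}$, and the second is a function of $(V_n)_{n>N}$. They are therefore almost surely the same for $\omega$, $\omega'$ and $\omega''$. Hence the matrices $F$ and $G$ in \eqref{eq.gh} both preserve $\mu_\omega$.

By Furstenberg's lemma \cite{fur}, if a subgroup of $SL(2,\R)$ preserves a probability measure on $\RP$, then either the subgroup is conjugate to a group of rotations, or the measure is carried by at most two points. In both cases $F^2$ and $G^2$ have a common complex eigenvector. So $\Phi(E)=0$ almost surely.

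{\bf Step 3}: If $\Ec$ contained $16N+1$ points, Step 2 would force $\Phi\equiv0$ almost surely, contradicting Step 1. Thus $\Ec$ is finite, and $\nu(\Ec)=0$ by Lemma \ref{lem.polar}(i). The remaining assertions follow from \eqref{eq.dos} and Theorem \ref{th.reg}.
\end{proof}

\begin{Remark}
Subject to the standing logarithmic moment, Assumption \ref{ass.bi} holds with $\ell=1$ in each of the following cases.
\begin{itemize}
\item The potential is i.i.d.\ and non-constant.
\item Its law is an ergodic Gibbs measure on a full shift with finitely many values, at least two, for an absolutely summable interaction. The interaction may have long range and a phase transition.
\item It has the form $V_n=U_n+\chi_n\zeta_n$, where $(U_n,\chi_n)$ is any ergodic process with $\P(\chi_0\ne0)>0$, and $(\zeta_n)$ is an independent non-constant i.i.d.\ sequence. Such a potential need not be weakly mixing, and the gaps between its noisy sites may be unbounded.
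\end{itemize}
The finite exceptional set cannot be removed. The stationary random dimer model satisfies Assumption \ref{ass.bi} with $\ell=2$, and for suitable parameters it has zeros of $\gamma$ which cause transport \cite{jss}.
\end{Remark}

\section{Application to the doubling map}\label{sec.dbl}

Let $(\sigma_n)_{n\in\Z}$ be independent fair bits and $x_n:=\sum_{k\ge1}2^{-k}\sigma_{n+k}\in\R/\Z$. Then $x_0$ is uniform and $x_{n+1}=2x_n$, so $(x_n)$ is a typical two-sided orbit of the doubling map. For a bounded measurable function $f$ on $\R/\Z$, consider the whole-line operator \eqref{eq.H} with
\begin{equation}\label{eq.dbl}
V_n=f(x_n).
\end{equation}
Any coupling constant is absorbed in $f$. Assumption \ref{ass.bi} may fail here, so we return to Theorem \ref{th.main}.

We use the following result of Avila, Damanik and Zhang \cite{adz1}. Consider a subshift of finite type with a fixed point, and a fully supported ergodic measure with local product structure. Then, for every non-constant H\"older continuous sampling function, the set $\Zc$ is discrete.

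\begin{Theorem}
Let $f$ be real, bounded, measurable and not almost everywhere constant, and let $V$ be given by \eqref{eq.dbl}. Then the conclusions of Theorem \ref{th.main} hold. If moreover $f$ is H\"older continuous, Anderson localization holds in the whole spectrum, and almost surely every eigenfunction satisfies \eqref{eq.rate}.
\end{Theorem}

\begin{proof}
The reflected potential is nondeterministic, as observed by Damanik and Killip \cite{dk}. Indeed, if $V_0$ were $\Gc_0$-measurable, it would be $\Gc_n$-measurable for every $n$ by induction. It would then be a tail function of $(\sigma_k)_{k\ge1}$, hence constant by Kolmogorov's zero-one law. Theorem \ref{th.main} therefore applies, by Remark \ref{rem.ass}.

If $f$ is H\"older continuous, then $\sigma\mapsto f(x_0)$ is a non-constant H\"older function on the full shift $\{0,1\}^\Z$, which has a fixed point and carries a fully supported product measure. By \cite{adz1}, $\Zc$ is countable. Lemma \ref{lem.polar}(i) gives $\nu(\Zc)=0$, and we conclude by \eqref{eq.dos} and Theorem \ref{th.main}.
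\end{proof}

\begin{Remark}
Unlike in \cite{bs,adz2}, the size of $f$ is unrestricted. On the other hand, those papers also treat invertible hyperbolic maps, such as the cat map. A potential sampled along such a map can be deterministic in both directions, and our results do not cover that case.
\end{Remark}

\end{document}
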